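\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Global smooth solutions of the 3D inviscid Boussinesq equations\\ near a stably stratified rest state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
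\maketitle

\begin{abstract}
We study the 3D Boussinesq equations without viscosity, diffusion or rotation, near the rest state with linear stable stratification. Consider a small, smooth and localized perturbation which is symmetric about a horizontal plane and has zero potential vorticity. We prove that the solution is global, decays like $t^{-1}$ and scatters. No axial symmetry is assumed, and the condition on the potential vorticity is necessary for this decay. The result covers a stratified fluid above a rigid plane which is slightly disturbed and released from rest.
\end{abstract}

\noindent{\bf Keywords:} inviscid Boussinesq equations, internal gravity waves, global solution, $Z$-norm, normal form, potential vorticity

\noindent{\bf Mathematics Subject Classification:} 35Q35, 76B70, 76B55, 35B40

\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for the 3D inviscid Boussinesq equations
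\begin{equation}\label{B}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla P=\theta e_3,\qquad \operatorname{div}u=0,\\
\p_t\theta+u\cdot\nabla\theta=-u_3,\\
(u,\theta)(0)=U_0=(u_0,\theta_0),
\end{cases}
\end{equation}
where $z=(x,y)\in\R^2\times\R$ and $e_3$ is the unit vector in the vertical direction $y$. The total buoyancy is $y+\theta$. Thus $U:=(u,\theta)=0$ is a fluid at rest with linear stable stratification.

Two properties preserved by the flow enter the main result. We call a field $U:\R^3\to\mathbb C^4$ \emph{symmetric} if its first two components are even in $y$ and its last two are odd in $y$. With $\omega=\operatorname{curl}u$, Ertel's \emph{potential vorticity} is
\begin{equation}\label{PV}
q=\omega\cdot(e_3+\nabla\theta),\qquad\text{and}\qquad \p_tq+u\cdot\nabla q=0 .
\end{equation}
We write $\jb a=(1+|a|^2)^{1/2}$ and $k_+=\max(k,0)$. The constants in $\ls$ and $\approx$ do not depend on time, on the data or on dyadic parameters. Decimal exponents are exact numbers.

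\begin{thm}\label{main}
Let $M\ge3200$. There are $\bar\ve,C>0$ with the following property. Suppose that $U_0$ is real and symmetric, $\operatorname{div}u_0=0$, $q|_{t=0}=0$ and
\begin{equation}\label{data}
\ve:=\sum_{|\beta|\le M}\|\jb z^{|\beta|+2}\p^\beta U_0\|_{L^2(\R^3)}\le\bar\ve .
\end{equation}
Then \eqref{B} has a unique global solution $U\in C([0,\infty),H^M(\R^3))$, and
\begin{equation}\label{decay}
\|U(t)\|_{W^{4,\infty}}\ls\ve\jb t^{-1},\qquad \|U(t)\|_{H^M}\ls\ve\jb t^{C\ve}.
\end{equation}
Moreover, $\|U(t)-U_{\rm lin}(t)\|_{L^2}\ls\ve^2\jb t^{-1/20}$ for some solution $U_{\rm lin}$ of the linearized equations.
\end{thm}

\begin{remark}\label{examples}
A symmetric solution is a flow in the half-space $y\ge0$ with an impermeable boundary. Smooth data with compact support in $y>0$ extend to symmetric data. The condition $q=0$ holds whenever $u_0=0$, as in the collapse of a mixed region \cite{Wu}. It also holds for all axisymmetric flows without swirl.
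\end{remark}

\begin{remark}
By \eqref{PV}, $\|q(t)\|_{L^\infty}$ is constant. Hence, among symmetric data satisfying \eqref{data}, the solution is global and tends to $0$ in $W^{1,\infty}$ \emph{if and only if} $q|_{t=0}=0$. Without the symmetry, linear waves decay in general only like $t^{-1/2}$ \cite{W,LT}. We prove no global result in that case, nor when $q\neq0$.
\end{remark}

\begin{remark}
If $U$ solves \eqref{B}, then $NU(Nt,z)$ solves the system with buoyancy frequency $N$. So every symmetric $C_0^\infty$ datum in one of the two classes of Remark \ref{examples}, however large, gives a global solution when the stratification is strong enough.
\end{remark}

\begin{remark}
Let $U$ be as in Theorem \ref{main}, and let $U+V$ be any solution with $\|V(0)\|_{H^3}=\delta\ll1$. The usual energy estimate and \eqref{decay} give $\frac d{dt}\|V\|_{H^3}\ls(\ve\jb t^{-1}+\|V\|_{H^3})\|V\|_{H^3}$. Thus $U+V$ exists for a time $\gtrsim\delta^{-1/(1+C\ve)}$, with no condition on its symmetry, localization or potential vorticity.
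\end{remark}

We now describe the closest earlier results.

\medskip\noindent
$\bullet$ {\bf Two space dimensions.}
Elgindi and Widmayer \cite{EW} proved stability of the stratified rest state up to time $\ve^{-4/3}$; see also Jurja and Ko \cite{JK}. Jurja and Widmayer \cite{JW} reached the time $\ve^{-2}$ for localized data. Extended time scales for rotating flows which depend on two variables are studied by Del Zotto, Melzi and Xiang \cite{DMX}.

\medskip\noindent
$\bullet$ {\bf Three space dimensions.}
The linear dispersion was analyzed by Widmayer \cite{W} and by Lee and Takada \cite{LT}. Widmayer \cite{W} and Takada \cite{T} treated the limit of strong stratification on bounded time intervals, which in our units have length of order $\ve^{-1}$. Stability beyond the time $O(\ve^{-1})$ is stated as an open problem in the introduction of \cite{JW}. Theorem \ref{main} answers this question, for all time, for symmetric flows with zero potential vorticity. We know of no earlier global decay result for \eqref{B} in the literature, even for axisymmetric flows.

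\medskip\noindent
$\bullet$ {\bf Rotating homogeneous fluids.}
For the Euler--Coriolis system, small global solutions were constructed by Guo, Pausader and Widmayer \cite{GPW} in the axisymmetric case, and by Ren and Tian \cite{RT} in general. That system has no stationary mode, and its dispersion relation is smooth away from the origin. Both properties fail for \eqref{B}.

\medskip
Our proof follows the scheme that Li, Tao and Yin \cite{LTY}, building on Ionescu and Pausader \cite{IP}, used for quasilinear Klein--Gordon equations on $\R^2\times\mathbb T$. One decomposes frequencies with two dyadic parameters and proves a $t^{-1}$ dispersive estimate with polynomial losses in both. A weighted $Z$-norm absorbs the losses. The high energy is allowed to grow like $t^{C\ve}$. A normal form \cite{S} makes the equation cubic, and the cubic terms are estimated without any analysis of their resonances.

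From \cite{GPW} we take the scaling and rotation fields $S$ and $\Omega$, and the principle that one can integrate by parts along them where the phase is small. As in \cite{RT}, we use vector-valued unknowns and weights in physical space.

The dispersion relation of \eqref{B} is $\Lambda=|\xi|/|\zeta|$, where $\zeta=(\xi,\eta)$ is dual to $(x,y)$. It vanishes on the vertical axis and has many quadratic resonances. Four points make the scheme work.
\begin{enumerate}
\item Symmetric linear waves are bounded by $t^{-1/2}(t^{1/2}+|z|)^{-1}$ (Lemma \ref{disp}). To exploit the decay in $z$, we apply the $Z$-norm to the source in Duhamel's formula, in the spirit of \cite{KP}, and not to the profile. This avoids the logarithmic divergence that limits the lifespan in \cite{LTY}.
\item The symbol of an interaction of three waves is bounded by a multiple of the sum of their frequencies $\Lambda$. This compensates for the lack of a mass gap in the normal form.
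\item An internal wave travels along a ray whose slope determines its frequency \cite{MR}. Three waves that meet far from the origin therefore have the same frequency and cannot be resonant. Lemma \ref{loc} turns this into a spatial localization of the resonant terms, uniformly as $\Lambda\to0$.
\item The equation $q=0$ expresses the stationary mode through nonlinear terms, but at the cost of an inverse horizontal derivative. A cancellation of horizontal means recovers this loss (Section \ref{s63}).
\end{enumerate}

Section 2 introduces the unknowns and the norms, and Section 3 contains the linear estimates. In Section 4 we reduce Theorem \ref{main} to two propositions, which are proved in Sections 5 and 6. The bilinear estimates are in Appendix A and the energy estimate is in Appendix B.

\section{Definitions and function spaces}

\subsection{Waves and the stationary mode}

Let $\PP$ be the Leray projection on the first three components, and let $JU=(0,0,\theta,-u_3)$. Then \eqref{B} reads
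\begin{equation}\label{Beq}
\p_tU=\PP JU+\PP Q^0,\qquad Q^0:=-u\cdot\nabla U .
\end{equation}
For $\xi\ne0$ put $\xi^\perp=(-\xi_2,\xi_1)$ and
\[
v_0=\Big(\frac{\xi^\perp}{|\xi|},0,0\Big),\qquad
v=\Big(-\frac{\eta\,\xi}{|\zeta||\xi|},\Lambda,0\Big),\qquad
v_\pm=\frac{(0,0,0,1)\mp iv}{\sqrt2}.
\]
The vectors $v_0,v_+,v_-$ form an orthonormal basis of the range of $\PP(\zeta)$. Let $\Pi_0,\Pi_\pm$ be the corresponding orthogonal projections, regarded as Fourier multipliers. We set
\[
G=\Pi_0U,\qquad W_\pm=\Pi_\pm U,\qquad W=W_++W_- ,
\]
so that $U=W+G$. If $a=v\cdot\widehat U$, the linear part of \eqref{Beq} gives $\p_ta=\Lambda\widehat\theta$ and $\p_t\widehat\theta=-\Lambda a$. Hence
\begin{equation}\label{Weq}
(\p_t-i\mu\Lambda)W_\mu=\Pi_\mu Q^0,\qquad\mu\in\{+,-\}.
\end{equation}

The projections preserve symmetric fields. A \emph{symmetric wave of sign $\mu$} is a symmetric field $F$ with $\Pi_\mu F=F$. If such a field is integrable, then
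\begin{equation}\label{van}
\widehat F(\xi,0)=0 .
\end{equation}
Indeed, the last two components are odd in $\eta$, and the first two components of $v_\mu$ vanish at $\eta=0$.

\subsection{Vector fields, frequency decomposition and the $Z$-norm}

The commuting fields $S=z\cdot\nabla$ and $\Omega=x^\perp\cdot\nabla_x$ act componentwise. Let $\cV=\{\p_1,\p_2,\p_3,S,\Omega\}$, and let $|\cV^{\le j}F|$ be the sum of $|VF|$ over all products $V$ of at most $j$ elements of $\cV$. We put
\[
|F|_j=\sum_{a+b\le j}|S^a\Omega^bF|,\qquad E(t)=\big\||\cV^{\le M}U(t)|\big\|_{L^2}.
\]

Fix $\varphi\in C_0^\infty(1/2,2)$ with $\sum_{k\in\mathbb Z}\varphi(2^{-k}s)=1$ for $s>0$. For $\bk=(k,l)\in\mathbb Z^2$ with $l\le k+1$, let $R_\bk$ be the multiplier with symbol $\varphi(2^{-k}|\zeta|)\varphi(2^{-l}|\xi|)$. Then $\sum_\bk R_\bk=I$ on $L^2$. We always write
\[
p=l-k\le1,\qquad z_\bk=(2^lx,2^ky),\qquad \zeta'=(2^{-l}\xi,2^{-k}\eta).
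\]
On the support of the symbol of $R_\bk$ we have $\Lambda\approx2^p$. Also
\begin{equation}\label{wts}
\jb{2^lz}\ls\jb{z_\bk}\ls\jb{2^kz}\ls2^{-p}\jb{2^lz}.
\end{equation}
For a kernel $K$ put $K_\bk(z)=2^{2l+k}K(z_\bk)$. Define $A_\bk F=K_\bk*|F|$ with $K=\jb z^{-10}$. Then $A_\bk A_\bk F\ls A_\bk F$, and $A_\bk$ is bounded on every $L^r$, also with the weights $\jb{2^lz}^s$, $0\le s\le3$.

A multiplier $\mathfrak a$ is \emph{regular} if $|\p_\xi^\alpha\p_\eta^\beta\mathfrak a|\ls_{\alpha,\beta}|\xi|^{-|\alpha|}|\zeta|^{-\beta}$. Examples are $\PP$, $\Pi_0$ and $\Pi_\pm$. In the variable $\zeta'$, the symbols of $\mathfrak a(D)R_\bk$ form a bounded subset of $C_0^\infty$. The fields $S,\Omega$ keep their form in this variable, and
\[
[S,\mathfrak a(D)]=-(S\mathfrak a)(D),\qquad[\Omega,\mathfrak a(D)]=(\Omega\mathfrak a)(D).
\]
Therefore, for each $n\ge0$, $S^a\Omega^b\mathfrak a(D)R_\bk F$ is a finite sum of terms
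\begin{equation}\label{rep}
2^{-nk}K_\bk*S^{a'}\Omega^{b'}\p^\beta F,\qquad a'+b'\le a+b,\quad|\beta|=n,
\end{equation}
with $K$ in a bounded set of Schwartz functions. This gives the first of the following bounds, and the second follows in the same way with a fattened cutoff:
\begin{equation}\label{mult}
|\mathfrak a(D)R_\bk F|_j\ls2^{-nk}A_\bk|\nabla^nF|_j,\qquad
|\mathfrak a(D)\nabla^nR_\bk F|_j\ls2^{nk}A_\bk|R_\bk F|_j .
\end{equation}
Here it is enough that $\mathfrak a$ be regular where $|\xi|\approx2^l$ and $|\zeta|\approx2^k$.

\begin{mydef}
Let
\[
\gamma_k=\min(2^{1.8k},2^{-5k}),\qquad
w(t,z)=\jb t^{-1}\big\langle\jb t^{-1/2}z\big\rangle^{-0.95},\qquad
\varrho_\bk(z)=\jb{z_\bk}\jb{2^lz}^{0.6}.
\]
For $F\in L^2$ define
\[
\|F\|_{X_t}=\sup_{\bk,z}\frac{|R_\bk F|_1(z)}{2^{p/20}\gamma_k\,w(t,2^kz)},\qquad
\|F\|_Z=\sup_\bk\frac{2^{l+k/2}\big\|\varrho_\bk|R_\bk F|_8\big\|_{L^2}}{2^{1.6p}\gamma_k}.
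\]
\end{mydef}

Summation over $\bk$ gives
\begin{equation}\label{sum}
\||F|_1\|_{L^\infty}+\|F\|_{W^{4,\infty}}\ls\jb t^{-1}\|F\|_{X_t},\qquad\|F\|_{L^2}\ls\|F\|_Z .
\end{equation}
By \eqref{wts}, $w(t,2^kz)\gtrsim\jb t^{-1}2^{0.95p}\jb{2^lz}^{-1}$, and so
\begin{equation}\label{Xsuff}
\|F\|_{X_t}\ls\jb t\,\sup_\bk\,2^{-p}\gamma_k^{-1}\big\|\jb{2^lz}|R_\bk F|_1\big\|_{L^\infty}.
\end{equation}

\subsection{Bilinear operators}

For a symbol $m$, scalar or with values in bilinear maps, we set
\[
T_m(F_1,F_2)(z)=(2\pi)^{-6}\iint e^{iz\cdot\zeta_0}m(\zeta_1,\zeta_2)\widehat F_1(\zeta_1)\widehat F_2(\zeta_2)\,d\zeta_1d\zeta_2,\qquad\zeta_0=\zeta_1+\zeta_2 .
\]
Given indices $\bk_i=(k_i,l_i)$, $i=0,1,2$, put $p_i=l_i-k_i$ and $\zeta_i'=(2^{-l_i}\xi_i,2^{-k_i}\eta_i)$. We call $m$ \emph{admissible} if $m=\mathfrak m(\zeta_0',\zeta_1',\zeta_2')$, where $\mathfrak m\in C_0^\infty(\R^9)$ is supported where $|\xi_i|\approx2^{l_i}$ and $|\zeta_i|\approx2^{k_i}$, and each derivative of $\mathfrak m$ is bounded independently of the indices. When we speak of $\mathfrak m$, the three variables are independent.

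For signs $\mu,\nu_1,\nu_2$ and $\Lambda_i=\Lambda(\zeta_i)$, put
\[
\Phi=\nu_1\Lambda_1+\nu_2\Lambda_2-\mu\Lambda_0,\qquad\Sigma=\Lambda_0+\Lambda_1+\Lambda_2 .
\]
An admissible symbol is \emph{resonant} if $|\Phi|\le\Sigma/6$ on the support of $\mathfrak m$.

\section{Some preliminary estimates}

\begin{lem}[Weighted Bernstein inequality]\label{bern}
Let $|K|+|\nabla K|\ls\jb z^{-9}$, $r\in\{2,\infty\}$ and $1/r+1/r'=1$. Then
\[
\|\jb{2^lz}^sK_\bk*H\|_{L^r}\ls2^{sl}\||z|^sH\|_{L^r}
\]
in each of the following cases:
\begin{itemize}
\item[(a)] $0\le s<2/r'$;
\item[(b)] $2/r'<s<1+2/r'$, and $\int_{\R^2}H(x,y)\,dx=0$ for almost every $y$.
\end{itemize}
\end{lem}

\begin{proof}
After an isotropic dilation we have $l=0$ and $k\ge-1$. Since $s<3$,
\[
\jb z^s(|K_\bk|+|\nabla_xK_\bk|)\ls\jb x^{-3}\,2^k\jb{2^ky}^{-3}.
\]
Let $\mathcal D=\{|x|\le1,\ |y|\le1\}$. Outside $\mathcal D$ we have $\jb z\ls|z|$, so Young's inequality handles $\mathbf 1_{\mathcal D^c}H$. For the other part,
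\[
\jb z^s|K_\bk*(\mathbf 1_{\mathcal D}H)|(z)\ls\jb x^{-3}\int2^k\jb{2^k(y-y')}^{-3}h(y')\,dy',
\]
where $h(y')=\int_{|x'|\le1}|H(x',y')|\,dx'$. In case (b), we compare $K_\bk(x-x',y-y')$ with $K_\bk(x,y-y')$ and use $\int_{|x'|\le1}H\,dx'=-\int_{|x'|>1}H\,dx'$. This gives the same bound with
\[
h(y')=\int\min(|x'|,1)\,|H(x',y')|\,dx' .
\]
In each case the condition on $s$ and H\"older's inequality give $h(y')\ls\||x|^sH(\cdot,y')\|_{L^r(\R^2)}$. Young's inequality in $y$ finishes the proof.
\end{proof}

We record two consequences. First, for $0\le s<2$,
\begin{equation}\label{A1}
A_\bk(|z|^{-s})\ls2^{sl}\jb{2^lz}^{-s}\le|z|^{-s}.
\end{equation}
Since $w(t,z)\approx\min(\jb t^{-1},\jb t^{-0.525}|z|^{-0.95})$, it follows from \eqref{mult} and \eqref{A1} that regular multipliers are bounded on $X_t$. Second, we may move the weight $\jb{z_\bk}$ inside the convolution $A_\bk$ and apply (a) with $K=\jb z^{-9}$ and $s=0.6$. This gives
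\begin{equation}\label{Zsuff}
2^{l+k/2}\|\varrho_\bk A_\bk F\|_{L^2}\ls2^{1.6p}\,2^{2.1k+k_+}\|\jb z^{1.6}F\|_{L^2}.
\end{equation}

\begin{lem}\label{osc}
Let $g(\rho,\phi)$ be $2\pi$-periodic in $\phi$ and supported in a fixed compact range of $\rho>0$. For $A\ge0$ and $B\in\R$,
\[
\mathcal J[g]:=\iint e^{i\rho(A\cos\phi+B)}g\,d\rho\,d\phi
\quad\text{satisfies}\quad
|\mathcal J[g]|\ls\jb A^{-1/2}\jb{A-|B|}^{-3}\|g\|_{C^5}.
\]
\end{lem}

\begin{proof}
The set where $|A\cos\phi+B|\le\tau$ has measure $\ls(\tau/A)^{1/2}$. Two integrations by parts in $\rho$ therefore give
\[
|\mathcal J[g]|\ls\|g\|_{C^2}\int\jb{A\cos\phi+B}^{-2}d\phi\ls\jb A^{-1/2}\|g\|_{C^2}.
\]
Next, $A^2-B^2=(A\sin\phi)^2+(A\cos\phi-B)(A\cos\phi+B)$. Integrating by parts in $\phi$ and in $\rho$,
\[
(A^2-B^2)\mathcal J[g]=\mathcal J\big[-i\rho^{-1}\p_\phi(A\sin\phi\,g)+i(A\cos\phi-B)\p_\rho g\big].
\]
Thus $(A-|B|)\mathcal J[g]=\mathcal J[\tilde g]$ with $\|\tilde g\|_{C^j}\ls\|g\|_{C^{j+1}}$. We apply this three times.
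\end{proof}

\begin{lem}[Main dispersive estimate]\label{disp}
If $F$ is a symmetric wave of sign $\mu$, then for $t\ge0$
\[
\|e^{i\mu t\Lambda}F\|_{X_t}\ls\|F\|_Z .
\]
\end{lem}

\begin{proof}
The fields $S,\Omega$ commute with $e^{i\mu t\Lambda}$. Fix $\bk$, and let $f$ be a component of $R_\bk F$, $SR_\bk F$ or $\Omega R_\bk F$. Then $f\in L^1$. The plane $\eta=0$ is invariant under dilations and horizontal rotations, so $\widehat f$ vanishes on it by \eqref{van}. Normalize $2^{l+k/2}\|\varrho_\bk|f|_7\|_{L^2}=1$ and put $T=2^pt$. We claim that
\begin{equation}\label{claim}
|e^{i\mu t\Lambda}f(z)|\ls\min\big(\jb T^{-1},\ \jb T^{-1/2}\jb{z_\bk}^{-1}\big).
\end{equation}
By \eqref{wts} the right side is $\ls2^{-1.5p}w(t,2^kz)$, so the lemma follows from \eqref{claim}.

We pass to the variables $z_\bk,\zeta'$ and rename them $z,\zeta$. Write $\zeta=\rho(\sin\vt\cos\phi,\sin\vt\sin\phi,\cos\vt)$. The phase $t\Lambda$ becomes $T\psi(\vt)$, where
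\[
\psi=D^{-1/2}\sin\vt,\qquad\psi'=D^{-3/2}\cos\vt,\qquad D=4^p\sin^2\vt+\cos^2\vt .
\]
On the support of $\widehat f$, each of $\rho$, $\sin\vt$ and $D$ is $\approx1$. After a shift of $\phi$, the quantity to be estimated is a constant times
\[
\mathcal I=\int_0^\pi e^{i\mu T\psi}\,\psi'(\vt)\,I(\vt)\,d\vt,\qquad I(\vt)=\mathcal J[h(\vt)],\qquad
h=\frac{\rho^2D^{3/2}\sin\vt}{\cos\vt}\,\widehat f,
\]
with $A=|x|\sin\vt$ and $B=y\cos\vt$.

\smallskip\noindent
{\bf Step 1: the amplitude.} We show that
\begin{equation}\label{amp}
\sup_\vt\|h(\vt)\|_{C^5_{\rho,\phi}}+\int_0^\pi\|\p_\vt h(\vt)\|_{C^5_{\rho,\phi}}d\vt\ls1 .
\end{equation}
On the Fourier side, $S$ and $\Omega$ become $-\rho\p_\rho-3$ and $\p_\phi$. The spherical coordinates are smooth near the support of $\widehat f$, and $H^7_{\rho,\phi}\subset C^5_{\rho,\phi}$.

If $p\le-3$, then $|\cos\vt|\approx1$ on the support. The weight $\varrho_\bk\ge\jb z$ bounds $\widehat f$ in $H^1_\vt(H^7_{\rho,\phi})$, which gives \eqref{amp}.

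If $p\ge-2$, then $\varrho_\bk\approx\jb z^{1.6}$. So $\widehat f$ is bounded in $H^{1.6}_\vt(H^7_{\rho,\phi})\subset C^{1,1/10}_\vt(H^7_{\rho,\phi})$. Since $\widehat f$ vanishes at $\vt=\pi/2$, we get $\|h\|_{H^7}\ls1$ and $\|\p_\vt h\|_{H^7}\ls|\vt-\pi/2|^{-9/10}$. Again \eqref{amp} follows.

\smallskip\noindent
{\bf Step 2: two bounds for $\mathcal I$.} Write $(|x|,|y|)=|z|(\cos\vt_0,\sin\vt_0)$ with $\vt_0\in[0,\pi/2]$. Put
\[
\lambda=\big\langle|z|\sin\vt_0\cos\vt_0\big\rangle,\qquad d(\vt)=|z|\,\big|\min(\vt,\pi-\vt)-\vt_0\big| .
\]
For $\vt\le\pi/2$ we have $A-|B|=|z|\sin(\vt-\vt_0)$. Hence, on the support of $h$,
\[
\jb{A-|B|}\approx\jb d,\qquad\lambda\ls\jb A\jb d,\qquad|\psi'|\ls|\sin\vt\cos\vt|\ls\jb z^{-1}\lambda\jb d .
\]
Lemma \ref{osc} gives $|\mathcal J[g]|\ls\lambda^{-1/2}\jb d^{-5/2}\|g\|_{C^5}$, and we have $\int\jb d^{-3/2}d\vt\ls\jb z^{-1}$. By \eqref{amp},
\begin{equation}\label{I1}
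|\mathcal I|\ls\lambda^{1/2}\jb z^{-2}.
\end{equation}
On the other hand, $I'=\mathcal J[\p_\vt h]+\mathcal J[i\rho(|x|\cos\vt\cos\phi-y\sin\vt)h]$. One integration by parts in $\vt$, which has no boundary terms, gives
\begin{equation}\label{I2}
|\mathcal I|\le T^{-1}\int|I'|\,d\vt\ls T^{-1}\lambda^{-1/2}.
\end{equation}
Note that $1\le\lambda\le\jb z$. For $T\le1$, \eqref{claim} follows from \eqref{I1}. For $T\ge1$, it follows from \eqref{I2} and from the geometric mean of \eqref{I1} and \eqref{I2}.
\end{proof}

\section{Two key propositions and the proof of Theorem \ref{main}}

From now on $U_0$ is as in Theorem \ref{main}, with $\ve>0$. A \emph{solution on $[0,T]$} is a solution $U\in C([0,T],H^M)$ of \eqref{B} for which $E(t)$ is bounded. It is symmetric by uniqueness, and $q\equiv0$ by \eqref{PV}.

\begin{prop}[Continuity of the norm]\label{cont}
For a solution on $[0,T]$, the function $t\mapsto\|U(t)\|_{X_t}$ is finite and continuous, and $\|U_0\|_{X_0}\ls\ve$.
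\end{prop}

\begin{prop}[Bootstrap estimate]\label{boot}
Let $U$ be a solution on $[0,T]$, and let $\ve\le\ve_1\le1$. Suppose that
\begin{equation}\label{hyp}
\|U(t)\|_{X_t}\le\ve_1,\qquad E(t)\ls\ve_1\jb t^{0.01}\qquad(0\le t\le T).
\end{equation}
Then $\|U(t)\|_{X_t}\ls\ve+\ve_1^2$ on $[0,T]$. Moreover, there are symmetric waves $Y_\mu(t)$ of sign $\mu$ such that
\begin{equation}\label{scat}
\|U-Y_+-Y_-\|_{L^2}\ls\ve_1^2\jb t^{-1/2},\qquad\|(\p_t-i\mu\Lambda)Y_\mu\|_{L^2}\ls\ve_1^2\jb t^{-1.05}.
\end{equation}
\end{prop}

We also need the local theory, for which see Appendix B.

\begin{prop}[Local existence and energy estimate]\label{lwp}
Divergence-free data with $E(0)<\infty$ have a unique solution on an interval whose length depends only on an upper bound for $E(0)$. Every solution satisfies
\begin{equation}\label{en}
E(t)\ls E(0)\exp\Big(C\int_0^t\big\||\cV^{\le1}U(s)|\big\|_{L^\infty}ds\Big).
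\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{data}, $E(0)\ls\ve$. Let $T^*$ be the maximal time of existence. Let $C_0\ge1$ exceed the constants in the two bounds for the $X_t$-norm in Propositions \ref{cont} and \ref{boot}, and put $\ve_1=4C_0\ve$.

Suppose that $\|U(t)\|_{X_t}\le\ve_1$ on $[0,T]$, where $T<T^*$. By \eqref{sum} and \eqref{en}, $E(t)\ls\ve\jb t^{C\ve_1}$. So \eqref{hyp} holds if $\bar\ve$ is small, and Proposition \ref{boot} gives
\[
\|U(t)\|_{X_t}\le C_0(\ve+\ve_1^2)\le\ve_1/2\qquad(0\le t\le T).
\]
By Proposition \ref{cont} this bound holds on all of $[0,T^*)$. Then $E$ is bounded on bounded intervals, so $T^*=\infty$, and \eqref{decay} follows.

By \eqref{scat}, $e^{-i\mu t\Lambda}Y_\mu(t)$ converges in $L^2$ to a limit $Y_\mu^\infty$, with an error $\ls\ve^2\jb t^{-1/20}$. We take for $U_{\rm lin}$ the real part of $\sum_\mu e^{i\mu t\Lambda}Y_\mu^\infty$.
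\end{proof}

\section{Proof of Proposition \ref{cont}}

{\bf Step 1: the data.} By \eqref{data} and Sobolev's inequality,
\begin{equation}\label{data2}
\big\|\jb z^2|\nabla^nU_0|_8\big\|_{L^2\cap L^\infty}\ls\ve\qquad(n\le18).
\end{equation}
Then \eqref{mult} and \eqref{A1} give $|R_\bk U_0|_1\ls\ve2^{1.8l-18k_+}\jb{2^lz}^{-1.8}$. By \eqref{Xsuff}, $\|U_0\|_{X_0}\ls\ve$.

\smallskip\noindent
{\bf Step 2: the nonlinearity.} The divergence theorem gives
\[
r\int_{|z|=r}|F|^2\le\int_{\R^3}\big(3|F|^2+2|F||SF|\big).
\]
We apply this to $\p^\beta F$ with $|\beta|\le2$, and use Sobolev's inequality on spheres of radius $r\ge1$ and on the unit ball. This yields $\jb z^{1/2}|F(z)|\ls\||\cV^{\le3}F|\|_{L^2}$. Hence $|\nabla^n(u_jU)|_1\ls E^2\jb z^{-1}$ for $n\le7$. Since $Q^0=-\sum_j\p_j(u_jU)$, \eqref{mult} and \eqref{A1} give
\[
|R_\bk Q^0|_1\ls E^2\,2^{k-7k_+}\,2^l\jb{2^lz}^{-1}\ls E^2\,2^p\gamma_k\jb{2^lz}^{-1}.
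\]
By \eqref{Xsuff}, $\|Q^0(t)\|_{X_0}\ls E(t)^2$.

\smallskip\noindent
{\bf Step 3: continuity.} The operators $\PP$ and $\PP J$ are bounded on $X_0$. Duhamel's formula for \eqref{Beq} shows that $U$ is bounded in $X_0$ on $[0,T]$. Then \eqref{Beq} shows that $U$ is Lipschitz with values in $X_0$. Finally, $w(t',z)/w(t,z)\to1$ uniformly in $z$ as $t'\to t$. \qed

\section{Proof of Proposition \ref{boot}}

\subsection{Reformulation of the equations}

Put $B_\mu(U,U')=-\Pi_\mu\sum_j\p_j(u_jU')$. The right side of \eqref{Weq} is
\[
B_\mu(W,W)+B_\mu(G,U)+B_\mu(W,G).
\]
Here $B_\mu(W,W)=\sum_{\nu_1,\nu_2}T_b(U,U)$, where $b=b^\mu_{\nu_1\nu_2}$ is the bilinear map
\[
b(\zeta_1,\zeta_2)(a_1,a_2)=-i\big[(\zeta_0,0)\cdot\Pi_{\nu_1}(\zeta_1)a_1\big]\,\Pi_\mu(\zeta_0)\Pi_{\nu_2}(\zeta_2)a_2 .
\]
The bracket contains the factor
\begin{equation}\label{null}
(\zeta_0,0)\cdot v(\zeta_1)=-\frac{\eta_1}{|\zeta_1|}\frac{\xi_0\cdot\xi_1}{|\xi_1|}+\eta_0\Lambda_1 .
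\end{equation}

Localize the output with $R_{\bk_0}$ and the inputs with $R_{\bk_1},R_{\bk_2}$. We include the symbol of $R_{\bk_0}$ and fattened cutoffs for the inputs in the bilinear symbol. Let $p^*=\max(p_0,p_1,p_2)$. The two terms of \eqref{null} are $2^{k_0+p_0}$ and $2^{k_0+p_1}$ times smooth functions of the $\zeta_i'$ with uniformly bounded derivatives. The functions $2^{-p^*}\Lambda_i$ also have uniformly bounded derivatives, and $\Sigma\approx2^{p^*}$.

Fix $\chi_0\in C_0^\infty(-1/6,1/6)$ equal to $1$ near $0$, and put
\[
\chi=\chi_0(\Phi/\Sigma),\qquad\mathfrak n=\frac{1-\chi}{i\Phi}\,b .
\]
After localization,
\begin{equation}\label{symb}
2^{-k_0}\mathfrak n\ \text{ is admissible},\qquad2^{-k_0-p^*}\chi b\ \text{ is admissible and resonant}.
\end{equation}
In particular $|\mathfrak n|\ls|\zeta_0|$, so $T_{\mathfrak n}$ maps $H^s\times H^s$ to $H^{s-1}$ for $s\ge2$. Define
\[
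\cN_\mu=\sum_{\nu_1,\nu_2}T_{\mathfrak n}(U,U),\qquad Y_\mu=W_\mu-\cN_\mu .
\]
Differentiating $\cN_\mu$ with the help of \eqref{Weq}, we obtain
\begin{equation}\label{Yeq}
(\p_t-i\mu\Lambda)Y_\mu=\cR_\mu+\cC_\mu,
\end{equation}
where
\begin{align*}
\cR_\mu&=\sum_{\nu_1,\nu_2}T_{\chi b}(U,U),\\
\cC_\mu&=B_\mu(G,U)+B_\mu(W,G)-\sum_{\nu_1,\nu_2}\big[T_{\mathfrak n}(Q^0,U)+T_{\mathfrak n}(U,Q^0)\big].
\end{align*}
The operator $B_\mu$ preserves symmetric fields, and $\Phi,\Sigma$ are even in $(\eta_1,\eta_2)$. So $Y_\mu$, $\cR_\mu$ and $\cC_\mu$ are symmetric waves of sign $\mu$.

\subsection{Preliminaries for the proof of Proposition \ref{boot}}

The proposition follows from two lemmas, in which \eqref{hyp} is assumed.

\begin{lem}\label{quad}
Each of $Q=Q^0,G,\cN_\pm$ satisfies $\|Q(t)\|_{X_t}\ls\ve_1^2$ and
\begin{equation}\label{Q2}
\big\|\jb z^{0.7}A_\bk|R_\bk Q|_8\big\|_{L^2}\ls\ve_1^2\,2^{l/10-15k_+}\jb t^{-0.52}.
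\end{equation}
\end{lem}

\begin{lem}\label{source}
We have $\|Y_\mu(0)\|_Z\ls\ve$ and $\|\cR_\mu(t)\|_Z+\|\cC_\mu(t)\|_Z\ls\ve_1^2\jb t^{-1.05}$.
\end{lem}

Indeed, $\int_0^t\jb{t-s}^{-a}\jb s^{-1.05}ds\ls\jb t^{-a}$ for $a=1$ and $a=0.525$. Hence
\[
\int_0^tw(t-s,z)\jb s^{-1.05}ds\ls w(t,z).
\]
Duhamel's formula for \eqref{Yeq}, with Lemmas \ref{disp} and \ref{source}, gives $\|Y_\mu(t)\|_{X_t}\ls\ve+\ve_1^2$. Since $U=Y_++Y_-+\cN_++\cN_-+G$, Lemma \ref{quad} gives the same bound for $U$. The first estimate in \eqref{scat} follows by summing \eqref{Q2}, and the second follows from \eqref{sum} and Lemma \ref{source}.

It remains to prove the two lemmas. We begin by interpolating between the two bounds in \eqref{hyp}. Put
\[
U_\bk=A_\bk|R_\bk U|_{12},\qquad d_\bk=2^{p/25}\min(2^{1.79k},2^{-20k}).
\]
Fix $t$ and $z$. Let $g(s,\phi)=R_\bk U(t,e^sO_\phi z)$ on $[-1,1]^2$, where $O_\phi$ is the horizontal rotation by the angle $\phi$. Then $\p_s,\p_\phi$ correspond to $S,\Omega$. By \eqref{hyp}, and by \eqref{mult} with $n=0$ or $n=2000$,
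\[
\|g\|_{C^0}\ls\ve_12^{p/20}\gamma_kw(t,2^kz),\qquad\|g\|_{C^{1200}}\ls\ve_12^{3k/2-2000k_+}\jb t^{0.01}.
\]
Here we used $M\ge3200$ and $\|A_\bk F\|_{L^\infty}\ls2^{3k/2}\|F\|_{L^2}$. The inequality $\|g\|_{C^{12}}\ls\|g\|_{C^0}^{0.99}\|g\|_{C^{1200}}^{0.01}$ now gives
\[
|R_\bk U|_{12}\ls\ve_1d_\bk\jb t^{0.0001}w(t,2^kz)^{0.99}\ls\ve_1d_\bk\min\big(\jb t^{-0.98},\ \jb t^{-0.53}|2^kz|^{-0.9}\big).
\]
Using \eqref{A1} for the first two bounds, and \eqref{hyp} and \eqref{mult} for the third, we obtain
\begin{subequations}
\begin{align}
\|U_\bk\|_{L^\infty}&\ls\ve_1d_\bk\jb t^{-0.98},\label{Ua}\\
\|\jb z^{0.9}U_\bk\|_{L^\infty}&\ls\ve_12^{l/25-20k_+}\jb t^{-0.53},\label{Ub}\\
\|U_\bk\|_{L^2}&\ls\ve_12^{-20k_+}\jb t^{0.01}.\label{Uc}
\end{align}
\end{subequations}

Below, $\bk=\bk_0$ is the output index and $k^*=\max(k_1,k_2)$. Only inputs with $k^*\ge k-3$ contribute. Let
\[
\Theta_k=\sum_{\bk_1,\bk_2:\ k^*\ge k-3}2^{k^*}U_{\bk_1}U_{\bk_2}.
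\]
Then
\begin{equation}\label{Theta}
\|\jb z^{1.8}\Theta_k\|_{L^\infty}\ls\ve_1^22^{-18k_+}\jb t^{-1.06},\qquad
\|\jb z^{0.9}\Theta_k\|_{L^2}\ls\ve_1^22^{-18k_+}\jb t^{-0.52}.
\end{equation}
For the first bound we use \eqref{Ub} twice. For the second we use \eqref{Ub} on the factor with the smaller $l_i$, and \eqref{Uc} on the other. The sum converges because $2^{\min(l_1,l_2)/25}\le2^{(l_1+l_2)/50}$ and $l_i\le k_i+1$.

\subsection{Proof of Lemma \ref{quad}}\label{s63}

It suffices to prove
\begin{equation}\label{Qgoal}
\begin{aligned}
\big\|\jb{2^lz}|R_\bk Q|_8\big\|_{L^\infty}&\ls\ve_1^2\,2^p\gamma_k\jb t^{-1},\\
\big\|\jb{2^lz}^{0.8}|R_\bk Q|_8\big\|_{L^2}&\ls\ve_1^2\,2^{0.8l-17k_+}\jb t^{-0.52}.
\end{aligned}
\end{equation}
The first line gives the $X_t$ bound by \eqref{Xsuff}. The second gives \eqref{Q2}, because $\jb z\le\max(1,2^{-l})\jb{2^lz}$.

\smallskip\noindent
{\bf Step 1: the formula for $G$.} Write $\omega=(\omega_h,\omega_3)$. Since $q=0$ and $\operatorname{div}\omega=0$, we have $\omega_3=-\omega\cdot\nabla\theta=-\operatorname{div}(\theta\omega)$. Using $q=0$ once more in the term $\theta\omega_3$,
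\[
\omega_3=-\nabla_x\cdot(\theta\omega_h)+\p_yH,\qquad H:=\theta\,\omega\cdot\nabla\theta .
\]
As $\widehat G=v_0\,\widehat\omega_3/(i|\xi|)$, we obtain $G=G'+G''$ with
\[
\widehat{G'}=-v_0\,\frac{\xi}{|\xi|}\cdot\widehat{\theta\omega_h},\qquad\widehat{G''}=v_0\,\frac{\eta}{|\xi|}\widehat H .
\]

\smallskip\noindent
{\bf Step 2: the quadratic terms.} Let $Q$ be $Q^0$, $G'$ or $\cN_\pm$. Then $R_\bk Q$ is a sum of terms $2^{k^*}T_m(R_{\bk_1}U,R_{\bk_2}U)$ with admissible $m$; for $\cN_\pm$ this is \eqref{symb}. Lemma \ref{bil} gives $|R_\bk Q|_8\ls A_\bk\Theta_k$. Now \eqref{Qgoal} follows from \eqref{Theta} and Lemma \ref{bern}(a), with $(r,s)=(\infty,1.8)$ and $(2,0.8)$.

\smallskip\noindent
{\bf Step 3: the term $G''$.} Since $H\in L^1$, the function $\widehat H$ is continuous. Also $G''=G-G'\in L^2$, while $|\xi|^{-1}$ is not square integrable near $\xi=0$. Therefore
\[
\widehat H(0,\eta)=0\qquad\text{for all }\eta .
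\]
The axis $\xi=0$ is invariant under dilations and horizontal rotations. So the same holds for each of the integrable functions $S^a\Omega^b\p^\beta H$ with $a+b\le8$ and $|\beta|\le18$. All these functions thus have zero horizontal means.

For $i\le19$, \eqref{mult} and \eqref{Ub} give $\jb z^{0.9}|\nabla^iU|_8\ls\ve_1\jb t^{-0.53}$. We use this for all three factors of $H$, or for two factors together with the bound on $E$. For $n\le18$ it follows that
\[
\big\|\jb z^{2.5}|\nabla^nH|_8\big\|_{L^\infty}+\big\|\jb z^{1.8}|\nabla^nH|_8\big\|_{L^2}\ls\ve_1^3\jb t^{-1.05}.
\]
The multiplier $2^{l-k}v_0\eta/|\xi|$ is regular where $|\xi|\approx2^l$ and $|\zeta|\approx2^k$. We use \eqref{rep} with $n=0$ for $k\le0$ and $n=18$ for $k>0$. Then Lemma \ref{bern}(b), with $(r,s)=(\infty,2.5)$ and $(2,1.8)$, gives
\begin{align*}
\big\|\jb{2^lz}^{2.5}|R_\bk G''|_8\big\|_{L^\infty}&\ls\ve_1^3\,2^{k+1.5l-18k_+}\jb t^{-1.05},\\
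\big\|\jb{2^lz}^{1.8}|R_\bk G''|_8\big\|_{L^2}&\ls\ve_1^3\,2^{k+0.8l-18k_+}\jb t^{-1.05}.
\end{align*}
These bounds imply \eqref{Qgoal} for $G''$. \qed

\subsection{Proof of Lemma \ref{source}}

{\bf Step 1: the cubic terms.} By \eqref{symb} and the divergence form of $B_\mu$, $R_\bk\cC_\mu$ is a sum of terms $2^kT_m(R_{\bk_1}U,R_{\bk_2}Q)$, possibly with the inputs exchanged. Here $m$ is admissible and $Q\in\{Q^0,G\}$. By Lemma \ref{bil},
\[
|R_\bk\cC_\mu|_8\ls2^kA_\bk\Xi_k,\qquad\Xi_k=\sum_Q\sum_{k^*\ge k-3}U_{\bk_1}\,A_{\bk_2}|R_{\bk_2}Q|_8 .
\]
By \eqref{Ub} and \eqref{Q2}, $\|\jb z^{1.6}\Xi_k\|_{L^2}\ls\ve_1^32^{-14k_+}\jb t^{-1.05}$. Since $2^{3.1k-13k_+}\le\gamma_k$, \eqref{Zsuff} gives $\|\cC_\mu\|_Z\ls\ve_1^3\jb t^{-1.05}$.

\smallskip\noindent
{\bf Step 2: the data.} By \eqref{data2}, \eqref{mult} and \eqref{Zsuff}, $\|\Pi_\mu U_0\|_Z\ls\ve$. By \eqref{data2}, \eqref{mult} and Lemma \ref{bern}(a), $U_0$ satisfies the second line of \eqref{Qgoal} at $t=0$, with $\ve$ in place of $\ve_1^2$. So the argument of Step 1 applies with $Q=U_0$ and gives $\|\cN_\mu(0)\|_Z\ls\ve_1\ve$. Hence $\|Y_\mu(0)\|_Z\ls\ve$.

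\smallskip\noindent
{\bf Step 3: the resonant terms.} By \eqref{symb}, $R_\bk\cR_\mu$ is a sum of terms
\begin{equation}\label{piece}
2^{k+p^*}T_m(R_{\bk_1}U,R_{\bk_2}U)
\end{equation}
with resonant $m$. We use $\varrho_\bk\ls\jb{z_\bk}^{1.6}$ and distinguish two cases.

\smallskip\noindent
{\bf Case 1: $\min(k_1,k_2)\ge k-10$.} Let $F$ be the sum of these terms. By Lemma \ref{loc}, \eqref{Theta} and \eqref{A1},
\[
\jb{z_\bk}^4|F|_8\ls A_\bk\Theta_k\ls\ve_1^2\,2^{1.8l-18k_+}\jb t^{-1.06}\ls\ve_1^2\,2^{1.6p}\gamma_k\jb t^{-1.06}.
\]
This suffices, because $2^{l+k/2}\|\jb{z_\bk}^{-2.4}\|_{L^2}\ls1$.

\smallskip\noindent
{\bf Case 2: $\min(k_1,k_2)<k-10$.} The two inputs play the same role, so assume $k_1<k-10$. Then $|k_2-k|\le3$, and $|\zeta_1|\le|\zeta_0|/100$ on the support of the integrand. On that support,
\[
0.99\,\Lambda_2\le\Lambda_0+\Lambda_1/100,\qquad5\Lambda_1\le7(\Lambda_0+\Lambda_2).
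\]
The first inequality follows from $|\xi_2|\le|\xi_0|+|\xi_1|$, and the second from $\Lambda_1-\Lambda_0-\Lambda_2\le|\Phi|\le\Sigma/6$. Hence $\Lambda_1+\Lambda_2\ls\Lambda_0$, and \eqref{piece} vanishes unless $2^{p^*}\ls2^p$.

Let $F$ be one such term, and put $\tilde z=2^{k_1-k}z_\bk$. Then
\[
\jb{z_\bk}\le2^{k-k_1}\jb{\tilde z},\qquad\|\jb{\tilde z}^{-2.4}\|_{L^{20}(dz)}\ls2^{-0.15k_1-0.1p}.
\]
By Lemma \ref{loc} and H\"older's inequality,
\begin{align*}
2^{l+k/2}\|\varrho_\bk|F|_8\|_{L^2}
&\ls2^{l+k/2}\,2^{k+p}\,2^{1.6(k-k_1)}\,2^{-0.15k_1-0.1p}\|U_{\bk_1}\|_{L^\infty}\|U_{\bk_2}\|_{L^{20/9}}\\
&\ls\ve_1^2\,2^{1.9p}\,2^{4.1k-18k_+}\,\big(2^{-1.75k_1}d_{\bk_1}\big)\,d_{\bk_2}^{0.1}\,\jb t^{-1.06}.
\end{align*}
In the last line we used \eqref{Ua}, \eqref{Uc} and $\|\cdot\|_{L^{20/9}}\le\|\cdot\|_{L^2}^{0.9}\|\cdot\|_{L^\infty}^{0.1}$. Since $1.79>1.75$, the sum over $\bk_1,\bk_2$ converges, and it is $\ls\ve_1^22^{1.6p}\gamma_k\jb t^{-1.06}$.

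The two cases give $\|\cR_\mu\|_Z\ls\ve_1^2\jb t^{-1.06}$. This proves Lemma \ref{source}, and with it Proposition \ref{boot}. \qed

\appendix

\section{Bilinear estimates}

\begin{lem}\label{bil}
If $m$ is admissible, then
\[
|T_m(F_1,F_2)|_j\ls A_{\bk_0}\big(A_{\bk_1}|F_1|_j\cdot A_{\bk_2}|F_2|_j\big).
\]
\end{lem}

\begin{proof}
By Fourier inversion in $\R^9$,
\[
\mathfrak m=\int e^{-i\sum_ih_i\cdot\zeta_i'}\,c(h_0,h_1,h_2)\,dh,\qquad|c|\ls\prod_i\jb{h_i}^{-10}.
\]
The exponential with $i=0$ translates the output, and the other two translate the inputs. This proves the case $j=0$.

Let $S_i=\zeta_i\cdot\nabla_{\zeta_i}$ and $\Omega_i=\xi_i^\perp\cdot\nabla_{\xi_i}$ for $i=1,2$. Put $S_0=S_1+S_2$ and $\Omega_0=\Omega_1+\Omega_2$. Then
\begin{equation}\label{leib}
\begin{aligned}
ST_m(F_1,F_2)&=T_m(SF_1,F_2)+T_m(F_1,SF_2)-T_{S_0m}(F_1,F_2),\\
\Omega T_m(F_1,F_2)&=T_m(\Omega F_1,F_2)+T_m(F_1,\Omega F_2)+T_{\Omega_0m}(F_1,F_2).
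\end{aligned}
\end{equation}
The fields $S_0,\Omega_0$ act on $\mathfrak m$ by dilating or rotating its three variables together. So $S_0m$ and $\Omega_0m$ are admissible, and they are resonant if $m$ is. The lemma follows by induction on $j$.
\end{proof}

\begin{lem}[Localization of resonant interactions]\label{loc}
Let $m$ be admissible and resonant, and let $\kappa=\min(k_0,k_1,k_2)$. Then
\[
\jb{2^{\kappa-k_0}z_{\bk_0}}^4\,|T_m(F_1,F_2)|_j\ls A_{\bk_0}\big(A_{\bk_1}|F_1|_{j+4}\cdot A_{\bk_2}|F_2|_{j+4}\big).
\]
\end{lem}

\begin{proof}
For a function $a(z,\zeta_1,\zeta_2)$, let $T_{am}$ denote the integral defining $T_m$ with the extra factor $a$. We write $a=\cO(L)$ if, for every resonant $m$, $T_{am}(F_1,F_2)$ equals $L$ times a sum of boundedly many terms
\[
T_{m'}(\Gamma F_1,F_2)\quad\text{or}\quad T_{m'}(F_1,\Gamma F_2),\qquad\Gamma\in\{1,S,\Omega\},\quad m'\text{ resonant}.
\]
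This property is preserved when $a$ is multiplied by a smooth function of the $\zeta_i'$ whose derivatives of all orders are uniformly bounded on the support of $\mathfrak m$. We shall prove
\begin{equation}\label{xy}
y=\cO(2^{-\kappa}),\qquad x=\cO(2^{-\kappa-p_0}).
\end{equation}
Since $2^{\kappa-k_0}z_{\bk_0}=(2^{\kappa+p_0}x,2^\kappa y)$, the lemma then follows from \eqref{leib}, four applications of \eqref{xy}, and Lemma \ref{bil}.

For $i=0,1,2$ we have
\[
S_ie^{iz\cdot\zeta_0}=\sqrt{-1}\,(z\cdot\zeta_i)\,e^{iz\cdot\zeta_0},\qquad\Omega_ie^{iz\cdot\zeta_0}=\sqrt{-1}\,(x\cdot\xi_i^\perp)\,e^{iz\cdot\zeta_0}.
\]
For $i=1,2$, the field $S_i$ acts on $\mathfrak m$ as
\[
\zeta_i'\cdot\nabla_{\zeta_i'}+2^{l_i-l_0}\xi_i'\cdot\nabla_{\xi_0'}+2^{k_i-k_0}\eta_i'\,\p_{\eta_0'},
\]
and $\Omega_i$ acts as $\xi_i'^\perp\cdot(\nabla_{\xi_i'}+2^{l_i-l_0}\nabla_{\xi_0'})$. Integration by parts therefore gives, for $i=0,1,2$,
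\[
z\cdot\zeta_i,\ \ x\cdot\xi_i^\perp=\cO\big(1+2^{l_i-l_0}+2^{k_i-k_0}\big).
\]
Put $\sigma_i=\eta_i\xi_i/|\xi_i|^2$, so that $2^{p_i}\sigma_i=\eta_i'\xi_i'/|\xi_i'|^2$. Then
\begin{equation}\label{ray}
x+y\sigma_i=\frac{(z\cdot\zeta_i)\xi_i+(x\cdot\xi_i^\perp)\xi_i^\perp}{|\xi_i|^2}
=\cO\big(2^{-l_i}+2^{-l_0}+2^{-p_i-k_0}\big)=\cO\big(2^{-\kappa-\min(p_0,p_i)}\big).
\end{equation}
For $i=1,2$ let $\tau_i=2^{\min(p_0,p_i)}(\sigma_0-\sigma_i)$. These are smooth functions of the rescaled variables, with uniform bounds. Subtracting two instances of \eqref{ray}, we get
\begin{equation}\label{ytau}
y\tau_i=\cO(2^{-\kappa}).
\end{equation}

We now use the resonance condition. Let $\delta=\max_{i=1,2}|\Lambda_0-\Lambda_i|$. Since $\nu_1+\nu_2-\mu$ is odd,
\[
\Sigma/6\ge|\Phi|\ge\Lambda_0-2\delta\ge(\Sigma-2\delta)/3-2\delta .
\]
Thus $\delta\ge\Sigma/16$. Moreover $\jb{\sigma_i}=1/\Lambda_i$, and $\jb\cdot$ is $1$-Lipschitz. Hence
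\[
|\tau_i|\ge2^{\min(p_0,p_i)}\frac{|\Lambda_0-\Lambda_i|}{\Lambda_0\Lambda_i}\gtrsim\frac{|\Lambda_0-\Lambda_i|}{\Sigma}.
\]
So $|\tau_1|^2+|\tau_2|^2\gtrsim1$ on the support of $\mathfrak m$. By \eqref{ytau},
\[
y=\frac{\tau_1\cdot(y\tau_1)+\tau_2\cdot(y\tau_2)}{|\tau_1|^2+|\tau_2|^2}=\cO(2^{-\kappa}).
\]
Finally, \eqref{ray} with $i=0$ gives $x=\cO(2^{-\kappa-p_0})$. This proves \eqref{xy}.
\end{proof}

\section{Local existence and the energy estimate}

We prove Proposition \ref{lwp}. Each $V\in\cV$ has constant divergence. For real $F$, $2\le r<\infty$ and $2/r=1/r_1+1/r_2$, an integration by parts in $\int|VF|^r$ gives
\[
\|VF\|_{L^r}^2\ls\|F\|_{L^{r_1}}\big\||V^2F|+|VF|\big\|_{L^{r_2}} .
\]
Hence the numbers $n_j=\||\cV^{\le j}F|\|_{L^{2(M-1)/j}}$, $0\le j\le M-1$, satisfy $n_j^2\ls n_{j-1}n_{j+1}$. As in the classical Gagliardo--Nirenberg inequality, it follows that
\begin{equation}\label{GN}
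\big\||\cV^{\le i}F|\,|\cV^{\le j}F|\big\|_{L^2}\ls\|F\|_{L^\infty}\big\||\cV^{\le M-1}F|\big\|_{L^2}\qquad(i+j\le M-1).
\end{equation}
One proves this first for $F\in C_0^\infty$, and extends it by radial truncation and mollification.

Replace $\Omega$ by $\tilde\Omega U=\Omega U-(-u_2,u_1,0,0)$. Let $\tilde E^2=\sum_V\|VU\|_{L^2}^2$, where $V$ runs over the products of at most $M$ of the operators $\p_j,S,\tilde\Omega$. Then $\tilde E\approx E$. These operators commute with $\PP$ and $J$, and
\[
[\p_j,u\cdot\nabla]=\p_ju\cdot\nabla,\qquad[S,u\cdot\nabla]=(Su-u)\cdot\nabla,\qquad[\tilde\Omega,u\cdot\nabla]=\tilde\Omega u\cdot\nabla .
\]
Let $F=(U,\nabla U,SU,\Omega U)$. Then $|[V,u\cdot\nabla]U|\ls\sum_{i+j\le M-1}|\cV^{\le i}F||\cV^{\le j}F|$. Since $J$ and $u\cdot\nabla$ are skew-adjoint and $\PP VU=VU$, \eqref{Beq} and \eqref{GN} give
\begin{equation}\label{dE}
\frac d{dt}\tilde E^2\ls\big\||\cV^{\le1}U|\big\|_{L^\infty}\,\tilde E^2 .
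\end{equation}

The solution is constructed by the usual regularization \cite[Chapter 3]{MB}. One replaces $Q^0$ in \eqref{Beq} by $-I_\delta(I_\delta u\cdot\nabla I_\delta U)$, where $I_\delta$ is a radial mollifier. This is an ordinary differential equation in the Hilbert space with norm $\tilde E$. The mollifier commutes with $\p_j$ and $\tilde\Omega$, and its iterated commutators with $S$ are convolutions with uniformly integrable kernels. So \eqref{dE} holds uniformly in $\delta$, and its right side is $\ls\tilde E^3$.

The approximations therefore exist on a common interval, whose length depends only on a bound for $E(0)$. They converge there in $L^2$, uniformly in time, to the unique solution in $C([0,T],H^M)$. By interpolation they also converge in the norm $\||\cV^{\le1}\cdot|\|_{L^\infty}$. The exponential bound for $\tilde E$ given by \eqref{dE} thus passes to the limit. Applying it on successive intervals, we obtain \eqref{en}. \qed

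\end{document}
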